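\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\tors}{{\rm tors}}

\begin{document}

\title{Nilpotent quotients of fundamental groups and derived equivalences
of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

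\tableofcontents

\section{Introduction}

It is a basic problem to decide how much of the topology of a smooth complex
projective variety $X$ is determined by its bounded derived category of
coherent sheaves $D(X)$. The fundamental group is not determined. Bak \cite{BAK}
and Schnell \cite{S} showed that a simply connected Calabi--Yau threefold can be
derived equivalent to one with fundamental group $(\Z/8)^2$. This leaves the
question of which quotients of $\pi_1(X)$ the derived category does remember.

\medskip

In this paper we answer the question for the torsion free nilpotent quotients.

\begin{defi}
Let $X$ be a connected complex algebraic variety. The Malcev group $\Gamma_X$ is
the image of $\pi_1(X,x)$ in its pro-unipotent completion over $\Q$.
Equivalently, it is the largest residually torsion free nilpotent quotient of
$\pi_1(X,x)$. We write $\fg(X,x)$ for the Lie algebra of the completion and
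$X^m\to X$ for the Malcev covering, which is the Galois covering with group
$\Gamma_X$.
\end{defi}

The abelian case is the theorem of Popa and Schnell \cite{PS}: derived equivalent
varieties have isogenous Picard varieties, and hence the same first Betti number.
Their main tool is Rouquier's isomorphism \cite{R} between the groups
$\Aut^0\times\Pic^0$ of the two varieties. Lombardi and Popa \cite{LP} showed
that the existence of a fibration over a curve of genus at least two is a derived
invariant. Caucci, Lombardi and Pareschi \cite{CLP}, \cite{CL} showed that an
equivalence identifies the Stein factorizations of the maps to certain quotients
of the two Albanese varieties. As far as we know, the derived invariance of the
nilpotent quotients of class two or more has not been established, even after
tensoring with $\Q$.

We prove the following integral statement.

\begin{theo}\label{main}
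Let $X$ and $Y$ be smooth complex projective varieties with $D(X)\simeq D(Y)$.
Then
\[ \Gamma_X\times\Z\;\cong\;\Gamma_Y\times\Z . \]
If $\Aut^0(X)$ is affine, then $\Gamma_X\cong\Gamma_Y$.
\end{theo}

Passing to quotients we get:

\begin{corr}
Let $D(X)\simeq D(Y)$. For every $k$, the largest torsion free quotients of
$\pi_1(X)$ and $\pi_1(Y)$ that are nilpotent of class at most $k$ become
isomorphic after multiplication by $\Z$. If both fundamental groups are
residually torsion free nilpotent, then
$\pi_1(X)\times\Z\cong\pi_1(Y)\times\Z$.
\end{corr}

The Hodge theory of these quotients is preserved as well.

\begin{theo}\label{hodge}
Let $(x,y)\in X\times Y$ be a point of the support of the kernel of an
equivalence $D(X)\simeq D(Y)$. Then $\fg(X,x)$ and $\fg(Y,y)$ are isomorphic as
pro-nilpotent Lie algebras with mixed Hodge structure.
\end{theo}

In particular the ranks of all lower central series quotients of $\pi_1$ are
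derived invariants. Also, for every $k$ the $k$-th Albanese manifolds \cite{HZ}
of $X$ and $Y$ have a common finite unramified covering.

By a theorem of Katzarkov \cite{K} the manifold $X^m$ is holomorphically convex,
so it has a proper map with connected fibres onto a normal Stein space, its
Remmert reduction. This space is also a derived invariant.

\begin{theo}\label{stein}
If $D(X)\simeq D(Y)$, then the Remmert reductions of $X^m$ and $Y^m$ are
biholomorphic. In particular the two Malcev coverings have isomorphic algebras of
holomorphic functions.
\end{theo}

Theorem \ref{main} is sharp in two ways. The factor $\Z$ is needed, and nilpotent
cannot be replaced by solvable.

\begin{theo}\label{sharp}
{\rm (a)} There are derived equivalent smooth projective threefolds $X$, $Y$ with
$\pi_1(X)=\Gamma_X$, $\pi_1(Y)=\Gamma_Y$ and $\Gamma_X\not\cong\Gamma_Y$.

{\rm (b)} There are derived equivalent smooth projective fourfolds $X$, $Y$ with
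torsion free metabelian fundamental groups such that
$\pi_1(X)\times\Z^k\not\cong\pi_1(Y)\times\Z^k$ for all $k$.
\end{theo}

The proofs go as follows. The support of the kernel gives fibrations of $X$ and
$Y$ over one normal variety $S$. This step is essentially contained in \cite{PS},
\cite{CLP} and \cite{CL}, and we include a proof of the version we need. Next we
show that $\Gamma_X$ and $\Gamma_Y$ are central extensions of $\Gamma_S$ by
lattices of the same rank. For this we use the strictness argument of \cite{K},
by which the fibres of the Albanese map are invisible in the Malcev completion
(see also \cite{C} and \cite{AC}). When $\Aut^0(X)$ is affine the lattices are
zero, and the results follow by putting these two known ideas together. In general
one has to compare the two extensions. We do this in Proposition \ref{char},
which matches certain characters of finite order on the two sides. The same
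proposition controls the ramification in Theorem \ref{stein}.

\medskip

We do not settle the corresponding problem for the whole fundamental group.

\bigskip

\noindent
{\bf Question.} Are the fundamental groups of derived equivalent varieties
commensurable up to finite kernels? In particular, is the finiteness of $\pi_1$ a
derived invariant?

\bigskip

Theorem \ref{main} cannot simply be applied to finite coverings. As the example
of Bak and Schnell shows, the finite coverings of $X$ and of $Y$ need not
correspond to each other.

\section{The Malcev group}

This section contains the proofs of Theorems \ref{main} and \ref{hodge}. We
first describe the Malcev group of a variety on which an abelian variety acts.
Then we show that a derived equivalence produces such actions on both sides.

\subsection{Weights and central extensions}

We use the theorem of Hain \cite{H}. For every pointed connected complex
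algebraic variety $(F,x)$, possibly singular or reducible, the lower central
quotients of $\fg(F,x)$ carry functorial mixed Hodge structures. These are
compatible with the bracket and induce Deligne's structure on $H_1(F,\Q)$.

The next lemma is the argument of \cite[Section 2]{K}, carried out modulo an
ideal.

\begin{lemma}\label{strict}
Let $X$ be smooth and projective and let $F\subset X$ be a connected closed
algebraic subset containing $x$. Let $\fa\subset\fg(X,x)$ be a closed ideal which
is a mixed Hodge substructure. If the image of $H_1(F,\Q)$ in $H_1(X,\Q)$ lies in
the image of $\fa$, then the image of $\fg(F,x)$ in $\fg(X,x)$ lies in $\fa$.
\end{lemma}
{\bf Proof.} Put $\fh=\fg(X,x)/\fa$. We may divide all Lie algebras by a term of
the lower central series and so assume that they are nilpotent. Since $H_1(\fh)$
is pure of weight $-1$, we have $\Gr^W_0\fh=0$ and $\Gr^W_{-1}\fh=H_1(\fh)$.

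The variety $F$ is compact, so $H_1(F,\Q)$ has weights $0$ and $-1$. The functor
$\Gr^W$ is exact. Hence the nilpotent Lie algebra $\Gr^W\fg(F,x)$ has
abelianization $\Gr^WH_1(F,\Q)$, and it is generated by its parts of weights $0$
and $-1$. The map $\Gr^W\fg(F,x)\to\Gr^W\fh$ is zero in weight $0$ because the
target is zero. It is zero in weight $-1$ because $H_1(F,\Q)\to H_1(\fh)$ is
zero. So it vanishes. By strictness, a morphism of mixed Hodge structures which
vanishes on $\Gr^W$ is zero. \hfill $\Box$

\medskip

We also need a standard topological fact. Let $f:X\to S$ be a surjective morphism
of projective varieties with connected fibres. Then $\pi_1(X)\to\pi_1(S)$ is
onto, and a homomorphism from $\pi_1(X)$ which is trivial on the fundamental
groups of all fibres factors through $\pi_1(S)$. Indeed, the associated covering
of $X$ is trivial on each fibre. It is therefore trivial on a neighbourhood of
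the fibre, and by properness on the preimage of an open subset of $S$. So it
descends to a covering of $S$.

\begin{prop}\label{central}
Let $X$ be smooth and projective, let $B$ be a quotient abelian variety of
$\Alb(X)$, and let
\[ X\stackrel{f}{\longrightarrow}S\longrightarrow B \]
be the Stein factorization of $X\to B$. Suppose that an abelian variety $A$ acts
on $X$, that $f$ is $A$-invariant, and that an orbit map induces an isomorphism
of $H_1(A,\Q)$ with the kernel of $H_1(X,\Q)\to H_1(B,\Q)$. Then:

{\rm 1)} There is a central extension
\[ 1\longrightarrow C\longrightarrow\Gamma_X\longrightarrow\Gamma_S
\longrightarrow1 \]
in which $C\cong\Z^{2\dim A}$. The group $C$ contains $\pi_1(A)$ with finite
index and injects into $H_1(X,\Z)/\tors$.

{\rm 2)} There is an isomorphism
$\fg(X,x)\cong H_1(A,\Q)\oplus\fg(S,f(x))$ of Lie algebras with mixed Hodge
structure, where the first summand is abelian.
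\end{prop}
{\bf Proof.} The action map $A\times X\to X$ shows that the image of $\pi_1(A)$
in $\pi_1(X,x)$ is central and is preserved by change of base point. So the image
$\fa$ of $\fg(A,0)=H_1(A,\Q)$ in $\fg(X,x)$ is a central ideal. It is a mixed
Hodge substructure by functoriality, and it injects into $H_1(X,\Q)$ by
assumption.

Let $\mathcal G$ be the pro-unipotent completion of $\pi_1(X,x)$ and put
$C=\Gamma_X\cap\exp\fa$. This group is central and injects into
$H_1(X,\Z)/\tors$. It contains $\pi_1(A)$, which spans $\fa$. Thus $C$ is a
lattice containing $\pi_1(A)$ with finite index.

A fibre $F$ of $f$ maps to a point of $B$, so the image of $H_1(F,\Q)$ lies in
the image of $\fa$. By Lemma \ref{strict}, applied with a base point on $F$, the
group $\pi_1(F)$ has trivial image in $\mathcal G/\exp\fa$. Hence
$\pi_1(X)\to\mathcal G/\exp\fa$ factors through $\pi_1(S)$. This gives maps
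\[ \Gamma_S\longrightarrow\Gamma_X/C,\qquad
\fg(S,f(x))\longrightarrow\fg(X,x)/\fa . \]
In the other direction, $f$ contracts the orbits of $A$. So
$\fg(X,x)\to\fg(S,f(x))$ kills $\fa$, and $\Gamma_X\to\Gamma_S$ kills $C$. All
these maps are compatible with the maps from $\pi_1(X)$, which surjects onto
$\pi_1(S)$. They are therefore mutually inverse, and 1) follows.

Polarizable Hodge structures are semisimple, so there is a Hodge projection
$H_1(X,\Q)\to H_1(A,\Q)$. Together with $f_*$ it defines a morphism
\[ \fg(X,x)\longrightarrow H_1(A,\Q)\oplus\fg(S,f(x)) \]
of Lie algebras with mixed Hodge structure. It is bijective because $f_*$ is onto
with kernel $\fa$. \hfill $\Box$

\subsection{A common base}

From now until the end of Section 3 we fix an equivalence $D(X)\simeq D(Y)$. By
Orlov's theorem \cite{O} it is given by a kernel $\cP\in D(X\times Y)$. Let $p$
and $q$ be the projections of $X\times Y$ to $X$ and $Y$, and let $Z$ be the
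support of $\cP$ with its reduced structure. We use the following known results.

\begin{enumerate}
\item[(i)] The projections $Z\to X$ and $Z\to Y$ are surjective with connected
fibres. The kernel $\cP$ also defines an equivalence $D(Y)\to D(X)$, which sends
$\cO_y$ to the derived restriction $\cP_y$ of $\cP$ to $X\times\{y\}$. See
\cite[Chapters 6 and 7]{HU}.

\item[(ii)] There is an isomorphism of algebraic groups
\[ R:\Aut^0(X)\times\Pic^0(X)\longrightarrow\Aut^0(Y)\times\Pic^0(Y) \]
such that $R(\varphi,\alpha)=(\psi,\beta)$ if and only if
\[ p^*\alpha\otimes(\varphi\times1)^*\cP\;\cong\;
q^*\beta\otimes(1\times\psi)_*\cP . \]
See \cite{R} and \cite[Lemma 3.1]{PS}.

\item[(iii)] If an abelian variety $A$ acts faithfully on $X$, then the induced
homomorphism $A\to\Alb(X)$ has finite kernel. This is the theorem of Nishi and
Matsumura \cite{MA}.
\end{enumerate}

Let $Q$ be the identity component of the group of those $\alpha\in\Pic^0(X)$ for
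which $R(1,\alpha)\in\{1\}\times\Pic^0(Y)$. It is an abelian subvariety of
$\Pic^0(X)$, and $R$ embeds it in $\Pic^0(Y)$. Its dual $B$ is thus a quotient of
both Albanese varieties. We obtain morphisms $b_X:X\to B$ and $b_Y:Y\to B$,
defined up to translation.

\begin{lemma}\label{base}
After a translation of $b_Y$, the Stein factorizations of $b_X$ and $b_Y$ have
the same middle term:
\[ X\stackrel{f}{\longrightarrow}S\stackrel{g}{\longleftarrow}Y,
\qquad S\longrightarrow B . \]
Moreover $f\circ p=g\circ q$ on $Z$.
\end{lemma}
{\bf Proof.} Put $d=b_X\circ p-b_Y\circ q:X\times Y\to B$. By (ii) we have
$\cP\otimes d^*\alpha\cong\cP$ for all $\alpha\in\Pic^0(B)=Q$.

Let $\nu:D\to Z$ be a map from a smooth connected projective curve. Choose a
cohomology sheaf $\mathcal H$ of $\cP$ whose support contains $\nu(D)$. Then
$\nu^*\mathcal H$ modulo torsion is a vector bundle of some rank $r>0$, and it is
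invariant under tensoring with $(d\nu)^*\alpha$. Taking determinants we see that
$(d\nu)^*\alpha^r$ is trivial for every $\alpha$. Since $Q$ is divisible,
$(d\nu)^*$ vanishes on $\Pic^0(B)$, so $d\nu$ is constant. By (i) the projective
variety $Z$ is connected. Hence $d$ is constant on $Z$, and we translate $b_Y$ so
that the constant is zero.

Let $f:X\to S_X$ and $g:Y\to S_Y$ be the first maps in the two Stein
factorizations, and let $Z'\subset S_X\times S_Y$ be the image of $Z$. A fibre of
$Z\to S_X$ is connected by (i). Its image in $S_Y$ lies in a fibre of the finite
map $S_Y\to B$, so this image is a point. Thus $Z'\to S_X$ is bijective, and by
symmetry so is $Z'\to S_Y$. Both are proper maps from a reduced scheme onto a
normal variety in characteristic zero. By Zariski's main theorem they are
isomorphisms. \hfill $\Box$

\medskip

Let $A_X\subset\Aut^0(X)$ be the image of $\Pic^0(Y)$ under the first component
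of $R^{-1}$. Define $A_Y\subset\Aut^0(Y)$ in the same way. Both are abelian
varieties.

\begin{lemma}\label{action}
The triples $(X,B,A_X)$ and $(Y,B,A_Y)$ satisfy the assumptions of Proposition
\ref{central}. The abelian varieties $A_X$ and $A_Y$ are isogenous.
\end{lemma}
{\bf Proof.} If $\varphi\in A_X$, then $\varphi\times1$ preserves $Z$ by (ii).
Given $x\in X$, choose $y$ with $(x,y)\in Z$. Then $f(\varphi x)=g(y)=f(x)$, so
$f$ is $A_X$-invariant. It follows that $A_X$ maps to the identity component
$K_X$ of the kernel of $\Alb(X)\to B$. By (iii) this map has finite kernel.

By construction $A_X$ is isogenous to $\Pic^0(Y)/Q$, and the latter is isogenous
to $K_Y$. So $\dim K_Y=\dim A_X\le\dim K_X$. By symmetry equality holds. Hence
$A_X\to K_X$ and $A_Y\to K_Y$ are isogenies, and all four abelian varieties are
isogenous. \hfill $\Box$

\medskip

\noindent
{\bf Proof of Theorem \ref{hodge}.} If $(x,y)\in Z$, then $f(x)=g(y)$. Call this
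point $s$. By Proposition \ref{central} and Lemma \ref{action},
\[ \fg(X,x)\cong H_1(A_X,\Q)\oplus\fg(S,s)\cong
H_1(A_Y,\Q)\oplus\fg(S,s)\cong\fg(Y,y). \]
\hfill $\Box$

\subsection{Characters of finite order}

Let $S^\circ\subset S$ be a smooth dense Zariski open subset over which $f$ and
$g$ are smooth. Denote its preimages by $X^\circ$ and $Y^\circ$. We say that a
character $\lambda$ of $\pi_1(S^\circ)$ of finite order is
{\em $X$-admissible} if $f^*\lambda$ factors through the surjection
\[ \pi_1(X^\circ)\longrightarrow H_1(X,\Z)/\tors . \]
Recall that the characters of $H_1(X,\Z)/\tors$ of finite order are exactly the
monodromies of the torsion line bundles in $\Pic^0(X)$.

\begin{prop}\label{char}
A character is $X$-admissible if and only if it is $Y$-admissible.
\end{prop}
{\bf Proof.} We begin with an observation about the kernel. The derived fibre of
the perfect complex $Rq_*R\mathcal{H}om(\cP,\cP)$ at $y$ is
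$R\Hom(\cP_y,\cP_y)$. By (i) it has no cohomology in negative degrees, and its
$H^0$ is spanned by the identity. So the cone of
$\cO_Y\to Rq_*R\mathcal{H}om(\cP,\cP)$ is locally a complex of free modules in
positive degrees. Consequently, for every open $U\subset Y$ and every line bundle
$N$ on $U$, multiplication by sections gives
\begin{equation}\label{hom}
H^0(U,N)\;\cong\;\Hom_{X\times U}(\cP,\cP\otimes q^*N).
\end{equation}

Let $\lambda$ be an $X$-admissible character of order $n$. We view it as a
$\mu_n$-torsor on $S^\circ$, that is, as a line bundle $L$ with a trivialization
of $L^n$. There is an $\alpha\in\Pic^0(X)$ with a trivialization of $\alpha^n$
whose restriction to $X^\circ$ is the torsor $f^*L$.

Put $Z^\circ=Z\cap(X\times Y^\circ)$. By Lemma \ref{base} the torsor
$p^*\alpha\otimes q^*g^*L^{-1}$ on $X\times Y^\circ$ has a section over
$Z^\circ$. Since the torsor is \'etale, the section extends uniquely to every
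infinitesimal neighbourhood of $Z^\circ$. Multiplication by it defines a natural
isomorphism
\[ e:\mathcal F\longrightarrow
\mathcal F\otimes p^*\alpha\otimes q^*g^*L^{-1} \]
for coherent sheaves $\mathcal F$ on $X\times Y^\circ$ supported on $Z^\circ$.
Its $n$-th iterate is the identity. The bounded derived category of such sheaves
is the full subcategory of $D(X\times Y^\circ)$ of complexes supported on
$Z^\circ$. So $e$ is defined, and natural, on this subcategory.

Write $R(1,\alpha)=(\psi,\beta)$. Restrict the isomorphism in (ii) to
$X\times\{y\}$ for $y\in Y^\circ$ and use $e$. We get
\[ \cP_{\psi^{-1}(y)}\cong\cP_y\otimes\alpha\cong\cP_y . \]
By (i) this forces $\psi(y)=y$. Hence $\psi=1$, and on all of $X\times Y$ there
is an isomorphism
\[ u:\cP\otimes p^*\alpha\longrightarrow\cP\otimes q^*\beta . \]
As $R$ is a homomorphism, $\beta^n$ is trivial. Fix a trivialization. The $n$-th
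iterate of $u$ is then an automorphism of $\cP$. By (\ref{hom}) with $U=Y$ it is
a constant, and we rescale $u$ so that the constant is $1$.

By (\ref{hom}) with $U=Y^\circ$, the composite
\[ u\circ e:\cP\longrightarrow\cP\otimes q^*(\beta\otimes g^*L^{-1}) \]
is multiplication by a section $s$ of $\beta\otimes g^*L^{-1}$ on $Y^\circ$. By
naturality $e$ commutes with $u$. So the $n$-th iterate of $u\circ e$ is the
identity, which means that $s^n=1$. Thus $s$ is an isomorphism of $\mu_n$-torsors
between $g^*L$ and $\beta|_{Y^\circ}$. Since $\beta\in\Pic^0(Y)$, the character
$\lambda$ is $Y$-admissible. The converse follows by symmetry. \hfill $\Box$

\subsection{Comparing the two extensions}

We need one well known fact about finite abelian groups.

\begin{lemma}\label{linear}
Let $T$ be a finite abelian group generated by $r$ elements and let $n>r$. Then
any two surjections $\Z^n\to T$ differ by an automorphism of $\Z^n$.
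\end{lemma}
{\bf Proof.} We bring a surjection $\delta$ to a fixed form by induction on $r$.
If $T=0$ there is nothing to do. Otherwise fix a decomposition $T=\Z/d\oplus T'$,
where $d$ is the exponent of $T$ and $T'$ is generated by $r-1$ elements.

The first component of $\delta$ is a unimodular row over $\Z/d$ of length
$n\ge2$. Elementary operations bring it to the form $(1,0,\ldots,0)$. Now
$\delta(e_2),\ldots,\delta(e_n)$ lie in $T'$. They generate $T'$ because
$d\,\delta(e_1)=0$. After subtracting from $e_1$ a combination of the other basis
vectors we have $\delta(e_1)=(1,0)$. It remains to apply the induction hypothesis
to $\Z^{n-1}\to T'$. \hfill $\Box$

\medskip

\noindent
{\bf Proof of Theorem \ref{main}.} By Proposition \ref{central} and Lemma
\ref{action}, the groups $\Gamma_X$ and $\Gamma_Y$ are central extensions of
$\Gamma_S$ by lattices $C_X$ and $C_Y$ of the same rank $r=2\dim A_X$. If
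$\Aut^0(X)$ is affine, then $r=0$ and $\Gamma_X\cong\Gamma_S\cong\Gamma_Y$.

In general put $H=\Gamma_S^{\ab}$. Since $C_X$ injects into $\Gamma_X^{\ab}$,
there is an exact sequence
\begin{equation}\label{ext}
0\longrightarrow C_X\longrightarrow\Gamma_X^{\ab}\longrightarrow H
\longrightarrow0,
\end{equation}
and $\Gamma_X$ is the fibre product $\Gamma_S\times_H\Gamma_X^{\ab}$. As $C_X$ is
a lattice, the extension (\ref{ext}) is determined by its connecting map
\[ \delta_X:\Hom(C_X,\Z)\longrightarrow\Ext(H,\Z)=\Hom(H_{\tors},\Q/\Z). \]

The image of $\delta_X$ is the kernel of
$\Ext(H,\Z)\to\Ext(\Gamma_X^{\ab},\Z)$. So it consists of the characters of
$H_{\tors}$ that vanish on the image of the torsion of $\Gamma_X^{\ab}$. The map
$H_1(X,\Z)\to\Gamma_X^{\ab}$ is onto with finite kernel, so this is also the
image of the torsion of $H_1(X,\Z)$.

Extend a character $\chi$ of $H_{\tors}$ to a character of $H$ of finite order,
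and let $\lambda$ be its pullback to $\pi_1(S^\circ)$. We have just seen that
$\chi$ lies in the image of $\delta_X$ if and only if $\lambda$ is
$X$-admissible. By Proposition \ref{char} the maps $\delta_X$ and $\delta_Y$ have
the same image $T$.

Now replace $\Gamma_X$ and $\Gamma_Y$ by their products with $\Z$. The connecting
maps become two surjections $\Z^{r+1}\to T$, and $T$ is generated by $r$
elements. By Lemma \ref{linear} they differ by an automorphism of $\Z^{r+1}$.
Hence $\Gamma_X^{\ab}\oplus\Z$ and $\Gamma_Y^{\ab}\oplus\Z$ are isomorphic over
$H$. Taking fibre products with $\Gamma_S$ over $H$ we get
$\Gamma_X\times\Z\cong\Gamma_Y\times\Z$. \hfill $\Box$

\section{Holomorphic functions on the Malcev covering}

Here we prove Theorem \ref{stein}. Let $S^m$ be the Malcev covering of $S$ and
let $\widetilde B$ be the universal covering of $B$. The space
$S\times_B\widetilde B$ is finite over $\widetilde B$, so it is Stein. As $S^m$
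is an unramified covering of one of its components, $S^m$ is Stein by \cite{ST}.

Let $V=\C^{\dim A_X}$ be the universal covering of $A_X$. The Remmert reduction
of $X^m$ need not be $V\times S^m$, because multiple fibres of $f$ can cause
ramification. The next lemma gives the correct description. Denote by
$N_X\subset\pi_1(S^\circ)$ the intersection of the kernel of
$\pi_1(S^\circ)\to\Gamma_S$ with the kernels of all $X$-admissible characters.

\begin{lemma}\label{remmert}
The Remmert reduction of $X^m$ is $V\times W_X$, where $W_X$ is a connected
normal space, finite and surjective over $S^m$. The part of $W_X$ lying over
$S^\circ$ is the unramified covering of $S^\circ$ defined by $N_X$.
\end{lemma}
{\bf Proof.} The action of $A_X$ on $X$ lifts to an action of $V$ on $X^m$. The
Albanese map lifts to a map from $X^m$ to the universal covering of $\Alb(X)$,
and this vector space contains $V$. Compose with a complex linear projection onto
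$V$. We get a $V$-equivariant holomorphic map $\xi:X^m\to V$. Therefore
\[ X^m\cong V\times M,\qquad M=\xi^{-1}(0), \]
and $M$ is a connected manifold. The map $f$ lifts to a $V$-invariant surjection
$f^m:X^m\to S^m$.

The map $(\xi,f^m):X^m\to V\times S^m$ is equivariant for $\Gamma_X$, which acts
on $V$ by translations. The subgroup $C_X$ acts on $V$ as a lattice, and
$\Gamma_X/C_X$ is the group of deck transformations of $S^m$. So $\Gamma_X$ acts
properly discontinuously on $V\times S^m$. It acts cocompactly on $X^m$, and
hence $(\xi,f^m)$ is proper. Thus $M\to S^m$ is proper and surjective. Let
$M\to W_X\to S^m$ be its Stein factorization. The space $W_X$ is normal and
connected, and it is Stein because it is finite over $S^m$. So $V\times W_X$ is
the Remmert reduction of $X^m$.

Over $S^\circ$ the points of $W_X$ are the connected components of the fibres of
$X^m\to S$. The map $X^\circ\to S^\circ$ is a fibre bundle with connected fibre
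$F$, and $\pi_1(X^\circ)$ maps onto $\Gamma_X$. Let $C_0\subset C_X$ be the image
of $\pi_1(F)$. It follows that over $S^\circ$ the space $W_X$ is the Galois
covering defined by
\[ \pi_1(S^\circ)\longrightarrow\Gamma_X/C_0 . \]

It remains to identify the kernel of this map with $N_X$. Let $H'$ be the
quotient of $H_1(X,\Z)/\tors$ by $C_0$. Since $C_X$ injects into
$H_1(X,\Z)/\tors$, the group $\Gamma_X/C_0$ embeds in $\Gamma_S\times H'$. The
characters of $H'$ of finite order separate its elements, and they are exactly
the $X$-admissible characters. So the kernel is $N_X$. \hfill $\Box$

\medskip

\noindent
{\bf Proof of Theorem \ref{stein}.} By Proposition \ref{char} we have $N_X=N_Y$.
So $W_X$ and $W_Y$ are isomorphic over the preimage of $S^\circ$ in $S^m$. Both
are connected normal spaces, finite and surjective over $S^m$. By the Riemann
extension theorem the isomorphism and its inverse extend, and $W_X\cong W_Y$.
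Finally $\dim A_X=\dim A_Y$ by Lemma \ref{action}, and we apply Lemma
\ref{remmert}. \hfill $\Box$

\section{Two examples}

In this section we prove Theorem \ref{sharp}. Both equivalences are relative
versions of Mukai's equivalence between an abelian variety and its dual
\cite{MU}. We use the following criterion \cite{HLS}. Given two smooth projective
families over the same smooth projective base, a line bundle on their fibre
product defines an equivalence of the total spaces if it does so on every fibre.

\subsection{The cyclic factor is needed}

It is classical that a factor $\Z$ cannot always be cancelled from a direct
product of groups (see e.g. \cite{HI}). As in the classical examples, the
obstruction below is a unit modulo an integer which does not lift to $\pm1$.

Let
\[ \widetilde G=SL_7({\mathbb F}_{29})\times SL_7({\mathbb F}_{43}). \]
This group is perfect, and its centre $T$ is isomorphic to $(\Z/7)^2$. Put
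$G=\widetilde G/T$. An automorphism of $G$ preserves the two simple factors. On
each factor it is conjugation by an element of $GL_7$, possibly composed with the
inverse transpose \cite{D}. So it lifts to an automorphism of $\widetilde G$
which acts on $T$ with determinant $\pm1$.

Let $\Pi_1$ and $\Pi_2$ be the fundamental groups of two projective curves of
different genera. We take the genera large enough that there are surjections
$\phi_i:\Pi_i\to\widetilde G$. Put
\[ \Delta=\{(a,b)\in\Pi_1\times\Pi_2\;:\;\phi_1(a)\phi_2(b)^{-1}\in T\},\qquad
\tau(a,b)=\phi_1(a)\phi_2(b)^{-1}. \]
Then $\tau:\Delta\to T$ is a homomorphism. The group $\Delta$ is the fundamental
group of a finite \'etale covering $\Sigma$ of the product of the two curves.

Choose an elliptic curve $E=\C/\Lambda$ and identify $T$ with $E[7]$. For
$k=1,2$ let $X_k\to\Sigma$ be the flat $E$-bundle whose monodromy is translation
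by $k\tau$. It is a smooth projective threefold with fundamental group
\[ \Gamma_k=\{(v,\gamma)\in\tfrac17\Lambda\times\Delta\;:\;
v\equiv k\tau(\gamma)\bmod\Lambda\}. \]
Orientable surface groups are residually free \cite{B}, and hence residually
torsion free nilpotent. The same is then true of the subgroup $\Gamma_k$ of
$\Z^2\times\Pi_1\times\Pi_2$. So $\Gamma_k$ is the Malcev group of $X_k$.

Translation by $t\in E$ acts on $\Pic^2(E)\cong E$ as translation by $2t$. Thus
$X_2=\Pic^2(X_1/\Sigma)$. The projection $X_1\to E/E[7]$ gives a line bundle on
$X_1$ of degree $49$ on the fibres over $\Sigma$. Since $49$ is prime to $2$,
there is a universal line bundle on $X_1\times_\Sigma X_2$. On each fibre it
differs from the Poincar\'e bundle by line bundles from the two factors. Hence
$D(X_1)\simeq D(X_2)$.

Part (a) of Theorem \ref{sharp} now follows from:

\begin{lemma}
The groups $\Gamma_1$ and $\Gamma_2$ are not isomorphic.
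\end{lemma}
{\bf Proof.} The group $\Delta$ has trivial centre, so the centre of $\Gamma_k$
is $\Lambda$. An isomorphism $\Gamma_1\to\Gamma_2$ therefore has the form
\[ (v,\gamma)\longmapsto(u(v)+c(\gamma),\theta(\gamma)), \]
where $u\in GL(\Lambda)$, $\theta\in\Aut(\Delta)$, and
$c:\Delta\to\Lambda\otimes\Q$ is a homomorphism. It follows that
\begin{equation}\label{det}
u(\tau(\gamma))=2\tau(\theta(\gamma))\qquad\mbox{whenever }c(\gamma)=0 .
\end{equation}

Let $N_i$ be the kernel of $\Pi_i\to G$, viewed as a subgroup of $\Delta$. The
elements of $\Delta$ with nonabelian centralizer are exactly those of
$N_1\cup N_2$, and the groups $N_1$ and $N_2$ are not isomorphic. So $\theta$
preserves each $N_i$. It induces an automorphism $\theta_1$ of
$\Pi_1=\Delta/N_2$ and an automorphism of $G=\Pi_1/N_1$. Let $\epsilon$ be a lift
of the latter to $\widetilde G$ as above. The homomorphisms $\phi_1\theta_1$ and
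$\epsilon\phi_1$ agree modulo the centre $T$, so they agree on $[\Pi_1,\Pi_1]$.

Put $J=N_1\cap[\Pi_1,\Pi_1]$. We have shown that $\tau\theta=\epsilon\tau$ on
$J$. Also $\tau(J)=T$, because $\widetilde G$ is perfect. The restriction of $c$
to $N_1$ is invariant under conjugation by $\Pi_1$, since $\Delta$ maps onto
$\Pi_1$. As $N_1$ has finite index, this restriction extends to a homomorphism
$\Pi_1\to\Lambda\otimes\Q$. Hence $c$ vanishes on $J$.

Now (\ref{det}) gives $u=2\epsilon$ on $T=E[7]$. Taking determinants we get
$\pm1\equiv\pm4\pmod 7$, which is false. \hfill $\Box$

\subsection{Solvable groups}

Let $G=(\Z/2)^2$ and let $I\subset\Z[G]$ be the augmentation ideal. The dual
lattice is $I^*=\Z[G]/\Z\sigma$, where $\sigma$ is the sum of the elements of
$G$. The groups of coinvariants are
\[ I_G=I/I^2\cong(\Z/2)^2,\qquad (I^*)_G\cong\Z/4 . \]
Let $E$ and $E'$ be elliptic curves. The group $G$ acts on the abelian threefold
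$A=E\otimes I$, and we let it act on $E'$ by translations through an isomorphism
$G\cong E'[2]$. Then
\[ X=(A\times E')/G,\qquad Y=(\widehat A\times E')/G \]
are dual abelian schemes over $E'/G$. The Poincar\'e bundle gives
$D(X)\simeq D(Y)$.

The fundamental groups are $(I\oplus I)\rtimes\Z^2$ and
$(I^*\oplus I^*)\rtimes\Z^2$. Both are torsion free and metabelian. The torsion
subgroups of their abelianizations are $(\Z/2)^4$ and $(\Z/4)^2$. These do not
change under multiplication by $\Z^k$, which proves part (b) of Theorem
\ref{sharp}. \hfill $\Box$

\begin{thebibliography}{99}

\bibitem{AC} {\bf R. Aguilar Aguilar, F. Campana} {\em The nilpotent quotients of
normal quasi-projective varieties with proper quasi-Albanese map.} Pure Appl.
Math. Q. 21 (2025), 911--929.

\bibitem{BAK} {\bf A. Bak} {\em The spectral construction for a
$(1,8)$-polarized family of abelian varieties.} Preprint, 2009.

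\bibitem{B} {\bf G. Baumslag} {\em On generalised free products.} Math. Z. 78
(1962), 423--438.

\bibitem{C} {\bf F. Campana} {\em Remarques sur les groupes de K\"ahler
nilpotents.} Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 307--316.

\bibitem{CL} {\bf F. Caucci, L. Lombardi} {\em Irregular fibrations of derived
equivalent varieties.} Preprint, 2022.

\bibitem{CLP} {\bf F. Caucci, L. Lombardi, G. Pareschi} {\em Derived invariance
of the Albanese relative canonical ring.} arXiv:2206.10739.

\bibitem{D} {\bf J. Dieudonn\'e} {\em La g\'eom\'etrie des groupes classiques.}
Third edition, Springer, 1971.

\bibitem{H} {\bf R. Hain} {\em The de Rham homotopy theory of complex algebraic
varieties I.} K-Theory 1 (1987), 271--324.

\bibitem{HZ} {\bf R. Hain, S. Zucker} {\em Unipotent variations of mixed Hodge
structure.} Invent. Math. 88 (1987), 83--124.

\bibitem{HLS} {\bf D. Hern\'andez Ruip\'erez, A. C. L\'opez Mart\'{\i}n,
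F. Sancho de Salas} {\em Relative integral functors for singular fibrations and
singular partners.} J. Eur. Math. Soc. 11 (2009), 597--625.

\bibitem{HI} {\bf R. Hirshon} {\em Some cancellation theorems with applications
to nilpotent groups.} J. Austral. Math. Soc. Ser. A 23 (1977), 147--165.

\bibitem{HU} {\bf D. Huybrechts} {\em Fourier--Mukai transforms in algebraic
geometry.} Oxford University Press, 2006.

\bibitem{K} {\bf L. Katzarkov} {\em Nilpotent groups and universal coverings of
smooth projective varieties.} J. Differential Geom. 45 (1997), 336--348;
arXiv:alg-geom/9510009.

\bibitem{LP} {\bf L. Lombardi, M. Popa} {\em Derived equivalence and
non-vanishing loci II.} In: Recent advances in algebraic geometry, London Math.
Soc. Lecture Note Ser. 417, 2015, 291--306.

\bibitem{MA} {\bf H. Matsumura} {\em On algebraic groups of birational
transformations.} Atti Accad. Naz. Lincei Rend. 34 (1963), 151--155.

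\bibitem{MU} {\bf S. Mukai} {\em Duality between $D(X)$ and $D(\hat X)$ with its
application to Picard sheaves.} Nagoya Math. J. 81 (1981), 153--175.

\bibitem{O} {\bf D. Orlov} {\em Equivalences of derived categories and K3
surfaces.} J. Math. Sci. 84 (1997), 1361--1381.

\bibitem{PS} {\bf M. Popa, C. Schnell} {\em Derived invariance of the number of
holomorphic 1-forms and vector fields.} Ann. Sci. \'Ecole Norm. Sup. 44 (2011),
527--536.

\bibitem{R} {\bf R. Rouquier} {\em Automorphismes, graduations et cat\'egories
triangul\'ees.} J. Inst. Math. Jussieu 10 (2011), 713--751.

\bibitem{S} {\bf C. Schnell} {\em The fundamental group is not a derived
invariant.} In: Derived categories in algebraic geometry, EMS Ser. Congr. Rep.,
2012, 279--285.

\bibitem{ST} {\bf K. Stein} {\em \"Uberlagerungen holomorph-vollst\"andiger
komplexer R\"aume.} Arch. Math. 7 (1956), 354--361.

\end{thebibliography}

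\end{document}
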